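# Paley graphs beyond the Weil barrier: VC-dimension, induced subgraphs and cliques

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of McDonald, Sahay and Wyman that the squares in $\mathbb F_q$ have VC-dimension $(1+o(1))\log_2q$. We also show that the Paley graph contains every graph on $(3/4-o(1))\log_2q$ vertices as an induced subgraph, improving the constant $1/2$ from 1981. It follows that every sufficiently large Paley graph has clique number at least $0.794\log_2q$.

## 1. Results

Let $\chi$ be the quadratic character of $\mathbb F_q$, with $q$ odd. For $q\equiv1\pmod4$, the Paley graph $P_q$ joins $x,y\in\mathbb F_q$ when $\chi(x-y)=1$. A set $\Gamma\subset\mathbb F_q$ *shatters* $Y$ if every subset of $Y$ equals $(\Gamma+x)\cap Y$ for some $x\notin Y$. The *VC-dimension* of $\Gamma$ is the largest size of a shattered set. It is at most $\log_2q$.

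Weil's bound lets one prescribe $\chi(y-x)$ for about $\frac12\log_2q$ values of $y$ at once. The best previous results I know on the following three problems rest on this.

* **VC-dimension.** McDonald, Sahay and Wyman [MSW] proved that the squares have VC-dimension at least $(\frac12-o(1))\log_2q$, and conjectured $(1+o(1))\log_2q$. This is still the status recorded in [BBC]. For $r$-th powers they proved $(\frac12-o(1))\log_rq$, and Rodgers and Sahay [RS] conjectured $(1+o(1))\log_rq$.
* **Induced subgraphs.** Bollobás and Thomason [BT] and Blass, Exoo and Harary [BEH] showed that $P_q$ contains every graph on $(\frac12-o(1))\log_2q$ vertices as an induced subgraph.
* **Cliques.** Kim, Yip and Yoo [KYY], following Thomason [T], combined pseudorandomness with Ramsey bounds to get $\omega(P_q)\ge(1-o(1))\log_{2.936}q\approx0.644\log_2q$. Larger bounds are known for special $q$, such as squares and the primes of [GR].

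**Theorem 1.** Fix $r\ge2$. Let $q\equiv1\pmod r$ be sufficiently large, and put
$$k=\lfloor\log_rq-\log_r\log_rq-20\rfloor .$$
The nonzero $r$-th powers shatter all but a proportion at most $1/q$ of the $k$-subsets of $\mathbb F_q$. In particular, the squares have VC-dimension $\log_2q-O(\log\log q)$.

This settles the conjecture of [MSW] for squares. It also proves the lower bound in the conjecture of [RS] for every $r$.

**Theorem 2.** Fix $\varepsilon>0$ and let $q\equiv1\pmod 4$. Let $\mathbf G$ be the labelled graph induced by $P_q$ on a uniformly random $n$-tuple of distinct vertices.

1. If $n\le(\frac34-\varepsilon)\log_2q$, then every graph $F$ on $[n]$ satisfies
$$\Pr(\mathbf G=F)=\bigl(1+O_\varepsilon(q^{-\varepsilon/2})\bigr)2^{-\binom n2}.$$
2. If $n\le(\frac32-\varepsilon)\log_2q$, then $\mathbf G$ is within total variation distance $O_\varepsilon(q^{-\varepsilon/4})$ of the uniform random graph.

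**Corollary 3.** For all sufficiently large $q\equiv1\pmod4$, $\ \omega(P_q)\ge0.794\log_2q$.

Newer Ramsey estimates (see [CFW]) can be inserted both in the argument of [KYY] and in ours. To reach $0.794$, the former would need $R(0.37k,k)\le2^{0.63k}$, where the Erdős–Szekeres bound is about $2^{1.15k}$.

I do not claim that the constants in Theorem 2 are optimal. The first cannot exceed $1$, because of subfield cliques when $q$ is a square. The second cannot exceed $2$, by counting.

**Method.** The Legendre symbol is the cokernel character of a 2-isogeny. McLeman and Rasmussen [MR] study the analogous characters for elliptic curves. We use all the 2-isogenies onto a torus of large dimension and estimate their character sums collectively.

Theorem 1 then follows from a high-moment argument in the tradition of [DE]. For Theorem 2 we show that few of these isogenies produce cohomology of small weight on configuration space. Twisted cohomology of configuration spaces has been applied to other character sums in [ES, Ma].

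## 2. Isogeny characters

For a finite ordered set $S$, let $U_S\subset\mathbb A^S$ be the variety of tuples with distinct coordinates. Map it to the torus $T=\mathbb G_m^{\binom S2}$ by $x\mapsto(x_i-x_j)_{i<j}$. The graph induced on $x$ is the class of this point in the cokernel of squaring on $T(\mathbb F_q)$.

The characters of that cokernel are indexed by graphs $H$ on $S$:
$$\chi_H(x)=\chi(f_H(x)),\qquad f_H=\prod_{ij\in H,\ i<j}(x_i-x_j).$$
For nonempty $H$, this is the cokernel character of the 2-isogeny onto $T$ that adjoins a square root of the product of the coordinates in $H$. The isogeny pulls back to the double cover $y^2=f_H$ of $U_S$. Let $L_H$ be the associated rank one local system, which is trivial when $H$ is empty.

Write $\alpha(H)$ for the independence number, and $\mathbb E$ for the average over tuples with distinct coordinates in $\mathbb F_q$.

**Lemma 4.** Let $H$ have $v\le q/2$ vertices, none isolated. Label each edge $ij$ by a nontrivial multiplicative character $\psi_{ij}$. Then
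$$\Bigl|\mathbb E\prod_{ij\in H}\psi_{ij}(x_i-x_j)\Bigr|\le(2v^2/\sqrt q)^{\alpha(H)}.$$

*Proof.* Let $I$ be a maximum independent set. Fix the other coordinates, and let $Y$ be their set of values. Up to a constant of modulus one, the summand is $\prod_{i\in I}g_i(x_i)$, where $|g_i|=1$ off $Y$. Weil's bound gives $|\sum_{x\notin Y}g_i(x)|\le v\sqrt q$. The sum over distinct $x_i\notin Y$ equals
$$\sum_{\sigma\in\mathrm{Sym}(I)}\operatorname{sgn}(\sigma)\prod_{\text{cycles }c}\ \sum_{x\notin Y}\prod_{i\in c}g_i(x).$$
A cycle of length at least two contributes at most $q$. So the total is at most $|I|!\,(v\sqrt q)^{|I|}$. There are at least $(q/2)^{|I|}$ tuples. ∎

## 3. Proof of Theorem 1

Put $\ell=\log_rq$, $\ m=2\lfloor\ell/8\rfloor$, $\ q'=q-k$ and $\mu=q'/r^k$. For large $q$,
$$r^{20}\ell/2\le\mu\le r^{21}\ell .$$
Let $\Gamma$ be the set of nonzero $r$-th powers. Choose distinct $y_1,\dots,y_k$ uniformly at random, and let $Y$ be their set. Fix $A\subset[k]$. For $x\notin Y$ define
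$$X(x)=\prod_{i\in A}r\,1_\Gamma(y_i-x)\prod_{i\notin A}\frac r{r-1}\bigl(1-1_\Gamma(y_i-x)\bigr).$$
Then $X(x)$ equals a constant $\kappa\in[2,r^k]$ if $x$ realises the pattern $A$, and is zero otherwise. Each factor has the form $1+\sum_\psi c_\psi\psi(y_i-x)$ with $|c_\psi|\le1$, where $\psi$ runs over the $r-1$ nontrivial characters with $\psi^r=1$.

**Distinct points.** For $1\le e\le m$, let
$$E_e=\mathbb E\prod_{j=1}^e(X(x_j)-1),$$
where all the $x_j$ and $y_i$ are distinct. Expanding gives a sum over labelled bipartite graphs in which no $x_j$ is isolated. At most $(kr^m)^a$ of these involve exactly $a$ of the $y_i$. After deleting isolated vertices, Lemma 4 bounds each such term by $(4\ell^2/\sqrt q)^{\max(a,e)}$.

Since $r^m\le q^{1/4}$, putting $\eta=8\ell^3q^{-1/4}$ gives
$$|E_e|\le\sum_{a\ge1}(\eta/2)^{\max(a,e)}\le(e+1)(\eta/2)^e\le\eta^e.\tag{1}$$

**Coincident points.** Because $X\in\{0,\kappa\}$, we have $(X-1)^n=a_n+b_n(X-1)$, where
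$$b_n=\frac{(\kappa-1)^n-(-1)^n}{\kappa},\qquad a_n=b_n+(-1)^n.$$
Here $a_1=0$ and $|a_n|,|b_n|\le\kappa^{n-1}$.

Let $D=\frac1{q'}\sum_{x\notin Y}(X(x)-1)$. Expand $\mathbb E D^m$, and group the $m$-tuples by the partition of $[m]$ that records their coincidences. Suppose a partition has $m-u$ blocks, $\sigma$ of them singletons. Then $\sigma\ge m-2u$. By (1) and $a_1=0$, its contribution is at most
$$(\kappa/q')^u\,2^m\eta^\sigma\le2^m\mu^{-u}\eta^{\max(0,m-2u)}$$
in absolute value. There are at most $\binom mum^u\le2^mm^u$ partitions with $m-u$ blocks. For large $q$ we have $\eta^2\le m/\mu\le1$, so
$$\mathbb ED^m\le4^m\sum_{u<m}(m/\mu)^u\eta^{\max(0,m-2u)}\le m\,(16m/\mu)^{m/2}.$$
Now $16m/\mu\le r^{-17}$ and $m/2\ge\ell/8-1$. Hence $\mathbb ED^m\le mr^{17}q^{-17/8}\le q^{-2}$.

If $A$ is not realised, then $D=-1$. Since $m$ is even, this has probability at most $q^{-2}$. A union bound over the $2^k\le q$ patterns completes the proof. ∎

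## 4. Weights

Let $H$ be a graph on $S$, with $|S|=v\ge2$. Define $w(H)$ to be the smallest weight in the mixed Hodge structure $H^*(U_S(\mathbb C),L_H)$, or $\infty$ if this cohomology vanishes.

**Lemma 5.** For every odd $q$,
$$\Bigl|\sum_{x\in U_S(\mathbb F_q)}\chi_H(x)\Bigr|\le v!\,q^{v-w(H)/2}.$$

*Proof.* Forgetting one of $j$ coordinates is a fibration whose fibre is homotopic to a wedge of $j-1$ circles. By Leray, the total Betti number of $L_H$ is at most $v!$. By duality, the weights of $H_c^*(U_S(\mathbb C),L_H)$ are at most $2v-w(H)$. By the trace formula, it suffices to transfer these two facts to characteristic $p\ne2$.

Over $\mathbb Z[1/2]$, compactify $U_S\cong\mathbb A^1\times\mathbb G_m\times M_{0,v+1}$ by $\mathbb P^1\times\mathbb P^1\times\overline M_{0,v+1}$. The boundary is a relative simple normal crossings divisor [Kn]. Let $\Delta$ be the union of the components along which $L_H$ ramifies. The local system extends over the complement of $\Delta$.

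The usual resolution of extension by zero gives a spectral sequence
$$E_1^{a,b}=\bigoplus_E H_c^b(E\setminus\Delta,L_H)\Longrightarrow H_c^{a+b}(U_S,L_H),$$
where $E$ runs over the $a$-fold intersections of the other boundary components. The monodromy around each component of $E\cap\Delta$ is $-1$. So $H_c^b=H^b$ on $E\setminus\Delta$, and $E_1^{a,b}$ is pure of weight $b$, both in Hodge theory and for Frobenius [D].

With $\mathbb Q_2$-coefficients, this is a spectral sequence of lisse sheaves on $\operatorname{Spec}\mathbb Z[1/2]$. Indeed, the extension by zero of a sheaf tamely ramified along a relative normal crossings divisor is locally acyclic (SGA 7, XIII). Thus the Frobenius weights and the Hodge weights agree, with multiplicity. ∎

In the rest of §§4–6 we work over $\mathbb C$.

**Lemma 6.** If $H$ has an edge, then $w(H)\ge2$.

*Proof.* The group $H^0$ vanishes, and $H^j$ has weights at least $j$. So it suffices to show that a smooth compactification of the double cover has no nonzero holomorphic 1-form.

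Let $\omega$ be a holomorphic 1-form, and let only $x_u$ vary. If $u$ has degree at most two, the resulting curves have rational components, so $\omega$ vanishes on them. Otherwise they are hyperelliptic curves with freely varying branch points, up to a quadratic twist. Their monodromy has finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$ by [A]. The class of $\omega$ on the fibres is monodromy invariant, hence zero, so again $\omega$ vanishes on the fibres. This holds for every $u$, so $\omega=0$. ∎

## 5. Integrating a point and colliding two points

We use mixed Hodge modules [S], with ordinary rather than perverse indexing of cohomology sheaves. A *variation* is an admissible graded-polarizable variation of rational mixed Hodge structure. Its *constituents* are its simple subquotients, which are pure. Whether a morphism is an isomorphism can be checked on the underlying complexes. We also use the following standard facts.

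* **(F1)** If $V$ is a pure variation of weight $k$ on a smooth variety, then $H^j(V)$ has weights at least $k+j$.
* **(F2)** For a complex on a vector space that is locally constant along scaling orbits, the stalk at $0$ is $R\Gamma$ and the costalk is $R\Gamma_c$ [KS, §3.7].
* **(F3)** Unipotent nearby cycles $\Psi$ commute with proper direct image, with external products, and with tensoring by variations that extend across the divisor. Along a smooth divisor, $\Psi$ is exact on variations, and is restriction on those that extend.

Stratify affine space by which coordinates coincide. All complexes below are constructible for this stratification. For such complexes we have one more fact.

* **(F4)** For a coordinate projection $\pi$, the functor $R\pi_!$ commutes with direct image from an open union of strata of the base. It also commutes with $\Psi$ along a difference of two base coordinates.

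To prove (F4), forget one coordinate $x$ at a time and compactify its line. Locally on the base, the complex is constant along rays near $x=\infty$. So the direct image to the base of its extension by zero to a small disc about $\infty$ vanishes. Both operations therefore commute with extension by zero at $\infty$, and they commute with the remaining proper direct image.

For a graph $G$ on $S$, put $K_G=Rj_*L_G$, where $j:U_S\hookrightarrow\mathbb A^S$. Near the stratum with blocks $C_1,\dots,C_s$, the complex $K_G$ is the external product of the $K_{G[C_a]}$, twisted by a rank one system $\mathcal N$ of order at most two that comes from the edges between blocks. By (F2), its cohomology on that stratum is
$$H^*(U_{C_1},L_{G[C_1]})\otimes\dots\otimes H^*(U_{C_s},L_{G[C_s]})\otimes\mathcal N.\tag{2}$$
The compactly supported cohomology of $\mathcal N$ on any subvariety has nonnegative weights, being a summand of that of a double cover.

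For $\emptyset\ne B\subset S$, let $\pi:\mathbb A^S\to\mathbb A^B$ be the projection, and define the variation
$$\Lambda(G,B)=R^{|S\setminus B|}\pi_!K_G\big|_{U_B}.$$
By (2), **its weights are nonnegative**. This is a form of the iterated Long–Moody construction [L], and the filtration in Lemma 8 is a form of factorization as in [BFS].

In the next two lemmas, $|B|\ge2$, $\ u\in B$, and $\rho:U_B\to U_{B\setminus u}$ is the projection. Also $M$ is a mixed Hodge structure and $V$ is a constituent of $\Lambda(G,B)\otimes M$. Since $\rho^*\rho_*V\subset V$, either $\rho_*V=0$, or $V=\rho^*V'$ with $V'$ simple.

**Lemma 7 (integration).** If $\rho_*V=0$, then every constituent of $R^1\rho_*V$ is a constituent of $\Lambda(G,B\setminus u)\otimes M(-j)$ for some $j\ge0$.

*Proof.* Factor $\rho$ as
$$U_B\xrightarrow{\ \iota\ }\mathbb A^1\times U_{B\setminus u}\xrightarrow{\ \bar\rho\ }U_{B\setminus u}.$$
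For a variation $W$ on $U_B$, the complex $R\bar\rho_!R\iota_*W$ is fibrewise dual to $R\Gamma(\mathbb A^1,\iota_!W^\vee)$. The latter has no $H^0$ because there is a puncture, and no $H^2$ by Artin vanishing. So $\Phi=R^1\bar\rho_!R\iota_*$ is an exact functor on variations.

By (F4) and induction, $R\pi_!K_G|_{U_B}$ is concentrated in degree $|S\setminus B|$, and
$$\Phi\Lambda(G,B)=\Lambda(G,B\setminus u).$$
Thus $\Phi V$ is a subquotient of $\Lambda(G,B\setminus u)\otimes M$.

Let $N:\psi\to\psi(-1)$ be the logarithm of monodromy on the unipotent nearby cycles of $V$ at $x_u=\infty$. Since $\rho_*V=0$, there is an exact sequence
$$0\to\ker N\to\Phi V\to R^1\rho_*V\to\operatorname{coker}N\to0.$$
As $N$ is nilpotent, its powers identify each constituent of $\operatorname{coker}N$ with $W(-j)$, for some constituent $W$ of $\ker N$ and some $j\ge1$. The lemma follows. ∎

For $t\in C\subset S$, let $G/C$ be the graph obtained by contracting $C$ to the vertex $t$. An outside vertex is joined to $t$ exactly when it has an odd number of neighbours in $C$.

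**Lemma 8 (collision).** Suppose $V=\rho^*V'$, and let $t\in B\setminus u$. There are a set $C\subset S$ with $C\cap B=\{u,t\}$ and a mixed Hodge structure $M_C$ such that $V'$ is a constituent of
$$\Lambda(G/C,B\setminus u)\otimes M\otimes M_C.$$
The weights of $M_C$ are nonnegative. **If $ut$ is an edge of $G$, they are at least $2$.**

*Proof.* Take $\Psi$ along $x_u-x_t$, and identify its zero locus in the base with $U_{B\setminus u}$. By (F3), $V'=\Psi V$ is a constituent of $\Psi\Lambda(G,B)\otimes M$. By (F4), $\Psi\Lambda(G,B)$ is computed by $R\pi_!\Psi K_G$.

*The filtration.* Partition $\mathbb A^{S\setminus B}\times U_{B\setminus u}$ into the loci $\Sigma_C$ on which $\{i:x_i=x_t\}=C$, with inclusions $i_C$. Then $\Psi K_G$ is a successive extension of the complexes $Ri_{C*}\,i_C^!\Psi K_G$.

Let $K^\circ$ be $K_{G[C]}$ written in the coordinates $z_i=x_i-x_t$, for $i\in C\setminus t$. Near $\Sigma_C$, the complex $K_G$ is $K_{G[C]}\boxtimes K_{G[S\setminus C]}$, twisted by the local system of the edges leaving $C$. Hence
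$$i_C^!\Psi K_G=(i_0^!\Psi K^\circ)\otimes K_{G/C}|_{\Sigma_C},$$
where $i_0$ is the inclusion of the origin. The derived direct image of the second factor to $\overline{\Sigma_C}$ is $K_{G/C}$.

By (F2) and (F4), the first factor is $\Psi R(z_u)_!K^\circ$. By scaling, over $z_u\ne0$ the complex $R(z_u)_!K^\circ$ is the constant complex $R\Gamma_c(\{z_u=1\},K^\circ)$, twisted by the local system of $z_u^{e/2}$. Here $e$ is the number of edges of $G[C]$.

So the first factor vanishes when $e$ is odd. When $e$ is even, it is
$$M_C=H_c^{|C|-2}(\{z_u=1\},K^\circ),$$
placed in degree $|C|-2$. This is a fibre of $\Lambda(G[C],\{u,t\})$, so its weights are nonnegative.

After applying $R\pi_!$, all the pieces lie in degree $|S\setminus B|$. Thus $\Psi\Lambda(G,B)$ has a filtration with quotients $M_C\otimes\Lambda(G/C,B\setminus u)$, for $e$ even. This proves everything except the last assertion.

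*The weight gain.* Suppose $ut$ is an edge. Since $e$ is even, $K^\circ$ descends to a complex $\bar K$ on $\mathbb P=\mathbb P(\mathbb A^{C\setminus t})$. Let $\Pi$ be the hyperplane $z_u=0$. There is an exact sequence
$$H^{|C|-3}(\Pi,\bar K)\to M_C\to H^{|C|-2}(\mathbb P,\bar K).$$

The right-hand term is cohomology of the quotient of $U_C$ by affine transformations. By Künneth it is a summand of $H^*(U_C,L_{G[C]})$, so it has weights at least $2$ by Lemma 6.

On every stratum of $\Pi$, one block contains the edge $ut$. By (2) and Lemma 6, the compactly supported cohomology of $\bar K$ on that stratum has weights at least $2$. So the left-hand term does too, and hence so does $M_C$. ∎

## 6. Few graphs have small weight

Call a set of vertices *even for $y$* if it contains an even number of neighbours of $y$.

**Proposition 9.** Let $H$ be a graph on $S$, with $|S|=v$ and $w=w(H)<\infty$.

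1. $v\le2w+\alpha(H)+1$.
2. Suppose $m\ge1$ and $w<2v/3-2m-2$. For every $Z\subset S$ with $|Z|\le2v/3$, there are an $m$-set $Y\subset S\setminus Z$ and at least $v-m-2-3w/2$ pairwise disjoint nonempty subsets of $S\setminus Y$, each even for every $y\in Y$.

*Proof.* We run a process with state $(G,B,V)$ and counters $a,b,c$. The graph $G$ is obtained from $H$ by contractions, so its vertices are the blocks of a partition of $S$. The set $B$ consists of vertices of $G$, and $V$ is a simple variation on $U_B$. We maintain three properties:

* (i) $H^*(U_B,V)$ has some weight at most $w$;
* (ii) $V$ has weight at least $a$;
* (iii) $V$ is a constituent of $\Lambda(G,B)\otimes M$, for some $M$ with weights at least $2b$.

By (F1) and (i), $V$ has weight at most $w$. Since $\Lambda(G,B)$ has nonnegative weights, we always have
$$a\le w,\qquad 2b\le w.\tag{3}$$

Start from $(H,S,L_H)$ with all counters zero, and fix a *sink* $o\in S$. At any time, at most one vertex of $B\setminus o$ is *current*. The others are *fresh*, and fresh vertices will always be singleton blocks. When there is no current vertex, we select a fresh one to become current. The current vertex $u$ is then removed from $B$ by one of three moves.

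* **Move A: $\rho_*V=0$.** By Leray, some constituent of $R^1\rho_*V$ satisfies (i). Replace $V$ by it and increase $a$ by one. Property (ii) follows from (F1) on the fibres, and (iii) from Lemma 7. No vertex is now current.
* **Move B: $V=\rho^*V'$, and $u$ has a fresh neighbour $t$ in $G$.** Apply Lemma 8 to $u,t$, and pass to $(G/C,B\setminus u,V')$. Increase $b$ by one and make $t$ current.
* **Move C: $V=\rho^*V'$, and $u$ has no fresh neighbour.** Record the block of $u$. Apply Lemma 8 to $u,o$, and pass to $(G/C,B\setminus u,V')$. Increase $c$ by one. No vertex is now current.

Moves B and C preserve (i), because $\rho_*V=V'$ and $R^1\rho_*V$ is a sum of copies of $V'(-1)$. They preserve (ii) trivially, and (iii) by Lemma 8.

A recorded block is even for every vertex that is fresh when it is recorded. It is then absorbed into the sink, so the recorded blocks are pairwise disjoint.

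*Part 1.* Always select a fresh vertex that has a fresh neighbour, and stop when this is impossible. Each Move C then immediately follows a Move B, so $c\le b$. At the end the fresh vertices form an independent set. By (3),
$$v-1-\alpha(H)\le a+b+c\le a+2b\le2w.$$

*Part 2.* Take $o\notin Z$. The hypothesis gives $m+1<v/3$, so initially more than $m$ fresh vertices lie outside $Z$. Whenever there is no current vertex, select from $Z$ if possible. Stop as soon as exactly $m$ fresh vertices outside $Z$ remain, and let $Y$ be their set.

Suppose a fresh vertex of $Z$ remains. Then every vertex outside $Z$ that became current did so through Move B. Hence
$$w\ge2b\ge2(v-1-|Z|-m)\ge2v/3-2m-2,$$
a contradiction.

So $B$ consists of $Y$, the sink and the current vertex. Therefore $a+b+c=v-m-2$, and (3) gives $c\ge v-m-2-3w/2$. The recorded blocks are the required sets. ∎

For a graph on $[v]$, *row $t$* means the set of edges from $t$ to later vertices.

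**Lemma 10.** Let $\mathcal W$ be a family of graphs on $[v]$. Suppose that, within $\mathcal W$, any choice of rows $1,\dots,t-1$ leaves at most $2^{d_t}$ choices for row $t$. Then
$$\#\{H\in\mathcal W:w(H)\le i\}\le(2v)^v\max_{|I|\le i}2^{\sum_{t\in I}d_t}.$$

*Proof.* Write $L_H=\bigotimes_tL_t$, where $L_t$ comes from row $t$ and is defined on $U_{\{t,\dots,v\}}$. For $I\subset[v]$, define
$$V_1=\mathbb Q,\qquad V_{t+1}=R^{\epsilon_t}\rho_{t*}(V_t\otimes L_t).$$
Here $\rho_t$ forgets $x_t$, and $\epsilon_t$ is $1$ for $t\in I$ and $0$ otherwise. The system $V_t$ depends only on $I$ and the first $t-1$ rows.

If $w(H)\le i$, then $L_H$ has cohomology in some degree at most $i$. By Leray and the projection formula, $V_{v+1}\ne0$ for some $I$ with $|I|\le i$.

Fix $I$. Let $R_t$ be the sum of $\operatorname{rank}V_t$ over all choices of the first $t-1$ rows that occur in $\mathcal W$. If $t\in I$, then $R_{t+1}\le v2^{d_t}R_t$.

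If $t\notin I$, the fibre of $V_{t+1}$ is the subspace of $V_t$ on which the fundamental group of the fibre of $\rho_t$ acts by the character $L_t$. Distinct rows give distinct characters, so these subspaces are linearly independent. Thus $R_{t+1}\le R_t$.

Hence at most $R_{v+1}\le v^v2^{\sum_{t\in I}d_t}$ graphs have $V_{v+1}\ne0$. Sum over $I$. ∎

**Proposition 11.** For $1\le i\le v$, the number of graphs on $[v]$ with $w(H)\le i$ is at most
$$2^{\frac23iv+O(v^{3/2}\log v)}.$$

*Proof.* Put $m=\lceil\sqrt v\rceil$. If $i\ge2v/3-2m-2$, apply Lemma 10 to all graphs, with $d_t=v-t$. Then
$$\sum_{t\in I}d_t\le iv-i^2/2\le\tfrac23iv+O(vm),$$
as required.

Otherwise put $s=\lceil v-m-2-3i/2\rceil$. Apply Proposition 9(2) repeatedly, taking $Z$ to be the union of the sets $Y$ already found. This gives disjoint $m$-sets $Y_1,Y_2,\dots$ covering more than $2v/3$ vertices. Each $Y_j$ comes with $s$ disjoint nonempty blocks that are even for all its members.

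There are at most $v/m$ sets $Y_j$, so these data can be chosen in $2^{O(v^{3/2}\log v)}$ ways. Fix the data, and let $\mathcal W$ be the family of all graphs satisfying these parity conditions.

Choose $h=\lfloor2v/3\rfloor$ vertices of $\bigcup Y_j$. Put them first, in a uniformly random order, followed by the other vertices. Choose one representative in each block. For each $j$ and each $t\le h$, the number of representatives for $Y_j$ among the first $t$ positions is hypergeometric with mean at most $st/h$. By Hoeffding's inequality and a union bound, there is an order for which all these numbers are at most $st/h+O(\sqrt{v\log v})$. Fix such an order.

Consider the vertex in position $t\le h$. At least $s(1-t/h)-O(\sqrt{v\log v})$ of its blocks contain a later vertex. Given the earlier rows, each such block imposes an affine condition over $\mathbb F_2$ on row $t$. These conditions are independent, because the blocks are disjoint. So we may take $d_t$ with
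$$d_t-v/3\le(h-s)(1-t/h)+O(\sqrt{v\log v})\qquad(t\le h),$$
and $d_t=v-t\le v/3$ for $t>h$.

Since $\max(h-s,0)\le\frac23(v-s)\le i+O(m)$, every $I$ with $|I|\le i$ satisfies
$$\sum_{t\in I}d_t\le\frac{iv}3+\frac h2\max(h-s,0)+O(v^{3/2}\log v)\le\frac23iv+O(v^{3/2}\log v).$$
Lemma 10 completes the proof. ∎

## 7. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* We may assume $q$ is large. Let $H$ be a nonempty graph on $[n]$. Deleting isolated vertices does not change $\mathbb E\chi_H$. Let $H'$ be the resulting graph, with $v$ vertices, and put
$$i(H)=\min\bigl(v,\max(w(H'),\alpha(H'))\bigr)\ge1.$$
Proposition 9(1) gives $v\le4\,i(H)$. Lemmas 4 and 5 therefore give
$$|\mathbb E\chi_H|\le n^{O(i(H))}q^{-i(H)/2}.$$

To count the graphs with $i(H)=i$, choose the $v\le\min(4i,n)$ non-isolated vertices and apply Proposition 11. There are at most $2^{i(2n/3+O(\sqrt n\log n))}$ such graphs. So for $\beta\in\{1,2\}$,
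$$\sum_{H\ne\emptyset}|\mathbb E\chi_H|^\beta\le\sum_{i\ge1}\Bigl(2^{2n/3+O(\sqrt n\log n)}\,q^{-\beta/2}\Bigr)^i.$$
When $n\le(3\beta/4-\varepsilon)\log_2q$, the right side is $O_\varepsilon(q^{-\varepsilon/2})$.

Fourier inversion on the cokernel of §2 gives
$$2^{\binom n2}\Pr(\mathbf G=F)=1+\sum_{H\neq\emptyset}(-1)^{|H\setminus F|}\,\mathbb E\chi_H.$$
The case $\beta=1$ proves part 1. The case $\beta=2$, with Parseval and Cauchy–Schwarz, proves part 2. ∎

*Proof of Corollary 3.* We apply Thomason's Ramsey argument [T], starting from a larger clique. Fix a small $\varepsilon>0$, and let $n=\lfloor(\frac34-\varepsilon)\log_2q\rfloor-1$. Theorem 2, applied to $K_n$ and $K_{n+1}$, shows that some $n$-clique has at least $(1-o(1))q2^{-n}\ge q^{1/4}$ common neighbours.

Write $\omega=\omega(P_q)$. The common neighbourhood has no clique of size $\omega-n+1$. Since $P_q$ is self-complementary, it has no independent set of size $\omega+1$. The Erdős–Szekeres bound gives
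$$q^{1/4}\le\binom{2\omega-n}{\omega-n}.$$

Let $h_2$ be the binary entropy function. If $\omega\le0.794\log_2q$, the right side is at most $q^{\theta+o(1)}$, where
$$\theta=(0.838+\varepsilon)\,h_2\!\left(\frac{0.044+\varepsilon}{0.838+\varepsilon}\right).$$
At $\varepsilon=0$ this equals $0.2488\ldots<\frac14$. For small $\varepsilon$ and large $q$ we have a contradiction. ∎

## References

* [A] N. A'Campo, *Tresses, monodromie et le groupe symplectique*, Comment. Math. Helv. 54 (1979).
* [BBC] I. Byrne, J. Byrne, S. M. Cioabă, *The VC-dimension of strongly regular graphs*, arXiv:2609.10330.
* [BEH] A. Blass, G. Exoo, F. Harary, *Paley graphs satisfy all first-order adjacency axioms*, J. Graph Theory 5 (1981).
* [BFS] R. Bezrukavnikov, M. Finkelberg, V. Schechtman, *Factorizable Sheaves and Quantum Groups*, Lecture Notes in Math. 1691 (1998).
* [BT] B. Bollobás, A. Thomason, *Graphs which contain all small graphs*, European J. Combin. 2 (1981).
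* [CFW] G. Chen, Q. Fan, C. Wang, *A new upper bound for diagonal Ramsey numbers $R(n,n)$*, arXiv:2612.04894.
* [D] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).
* [DE] H. Davenport, P. Erdős, *The distribution of quadratic and higher residues*, Publ. Math. Debrecen 2 (1952).
* [ES] J. Ellenberg, M. Shusterman, *Averages of arithmetic functions over conductors of function fields*, arXiv:2601.01242.
* [GR] S. W. Graham, C. J. Ringrose, *Lower bounds for least quadratic non-residues*, in Analytic Number Theory, Birkhäuser (1990).
* [Kn] F. Knudsen, *The projectivity of the moduli space of stable curves II*, Math. Scand. 52 (1983).
* [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer (1990).
* [KYY] S. Kim, C. H. Yip, S. Yoo, *Paley-like quasi-random graphs arising from polynomials*, arXiv:2405.09319.
* [L] D. D. Long, *Constructing representations of braid groups*, Comm. Anal. Geom. 2 (1994).
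* [Ma] Z. Y. Ma, *Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\mathbb F_q[t]$*, arXiv:2606.26440.
* [MR] C. McLeman, C. Rasmussen, *Class number formulas via 2-isogenies of elliptic curves*, arXiv:1008.4766.
* [MSW] B. McDonald, A. Sahay, E. L. Wyman, *The VC-dimension of quadratic residues in finite fields*, arXiv:2210.03789.
* [RS] B. Rodgers, A. Sahay, *The VC-dimension of random subsets of finite groups*, arXiv:2506.14219.
* [S] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
* [T] A. Thomason, *Pseudo-random graphs*, Ann. Discrete Math. 33 (1987).
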